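\documentclass[12pt]{amsart}
\usepackage{amssymb}

\title[The topological 4-genus in twist families]{The topological 4-genus of a twist family can encode any recursively enumerable set}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{restated}{Theorem \ref{upper}}
\theoremstyle{definition}
\newtheorem{define}[theorem]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\gt}{g_4^{\mathrm{top}}}
\newcommand{\Bl}{\operatorname{Bl}}
\newcommand{\ep}{\varepsilon}

\begin{document}

\begin{abstract}
We show that every non-empty recursively enumerable set of integers is the set of parameters at which the topological 4-genus is least in some family of knots obtained by twisting three strands. It follows that, for certain fixed $g$ and $b$, deciding whether a hyperbolic knot of bridge number at most $b$ has topological 4-genus at most $g$ is equivalent to the halting problem.
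\end{abstract}

\maketitle

\section{Introduction}

Many of the oldest knot invariants are minima over infinite sets, and it is not clear from their definitions that they can be computed. Normal surface theory has dealt with several of them. For example, Alexander Coward \cite{coward} gave an algorithm for the bridge number of a hyperbolic knot. The invariants which involve a fourth dimension have resisted such methods. Chief among them are the smooth 4-genus and the \emph{topological 4-genus} $\gt(K)$, the least genus of a locally flat oriented surface in $B^4$ bounded by $K$. The published lower bounds that we know for problems of this kind are NP-hardness results for links \cite{drst}; see the surveys of Marc Lackenby \cite{lackenby} and Ciprian Manolescu \cite{manolescu}. In this paper we determine the exact degree of unsolvability of $\gt$, and show that it is already reached when a single twist region of a single diagram is varied.

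\begin{theorem}\label{main}
Let $S\subseteq\Z$ be a non-empty recursively enumerable set. Then there are a knot $K\subseteq S^3$, a disc $E$ meeting $K$ transversely in three points, and an integer $g$, such that the knot $K_e$ obtained from $K$ by $6e$ full twists along $E$ satisfies
\[
\gt(K_e)=\begin{cases} g & \text{if } e\in S,\\ g+1 & \text{if } e\notin S.\end{cases}
\]
\end{theorem}

\begin{corollary}\label{cor}
There are integers $g$ and $b$ for which the following problem is equivalent to the halting problem: given a diagram of a hyperbolic knot $K$ of bridge number at most $b$, decide whether $\gt(K)\le g$.
\end{corollary}

Thus there is a twist family whose topological 4-genus drops exactly when $e$ is prime. By Coward's theorem, the knots in Corollary \ref{cor} form a class that can be recognised algorithmically. The constant $g$ is large, and we make no attempt to estimate it. We do not settle the case $g=0$, which is the slice problem. Nor do we settle the computability of the smooth 4-genus or of the unknotting number.

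The proof is a reduction from Hilbert's tenth problem. Such reductions are known for embedding problems in high dimensions \cite{fwz}. For knots there are two difficulties.

The first is to find integer unknowns in a surface of bounded genus. We use the slice discs for $K\#{-K}$ which come from Christopher Zeeman's twist spinning \cite{zeeman}. If the Alexander module of $K$ is annihilated by $(t^6-1)^2$, then $6n$ twists act on it as $1+n(t^6-1)$. This is linear in $n$, and the same $n$ acts on every summand at once. To make an arbitrary surface behave as though it had been built from such discs, we tie knots of large and opposite signatures into the two halves. Bounding the genus by metabelian signatures goes back to Andrew Casson and Cameron Gordon \cite{cassongordon} and Patrick Gilmer \cite{gilmer}. We use the $L^2$ form of the method, in which the signatures are chosen to overwhelm a Cheeger--Gromov constant. That idea is due to Tim Cochran and Peter Teichner \cite{ct}, and it was applied to the 4-genus in \cite{cha08} and \cite{cmp}. The version needed here is Theorem \ref{lower}.

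The second difficulty is to turn a solution of the equations into a surface. For this we use a theorem of Cochran, Stefan Friedl and Teichner \cite{cft}, which we extend from discs to surfaces. The terms are defined in Section 2.

\begin{restated}
Let $R$ bound a smooth surface $F\subseteq B^4$, and let $c$ be an unlink in $S^3\setminus R$ whose components are null-homotopic in $B^4\setminus F$. Then every infection of $R$ along $c$ bounds a locally flat copy of $F$ in $B^4$.
\end{restated}

A solution of the equations only makes our curves vanish in an Alexander module, which is far weaker than being null-homotopic. Further relations would close the gap, but extra handles would raise the genus. We observe that a handle carries two curves, and that only one of them is needed to impose a relation on the Alexander module. The other can be routed along any element of the second derived subgroup without affecting the lower bound. In this way we make the relevant second derived subgroup central at no cost.

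Section 2 fixes notation and records the results that we quote. Section 3 proves upper and lower bounds for the genus of an infected knot, and shows that upper bounds on $\gt$ always have finite certificates. Section 4 contains the reduction and the proofs of Theorem \ref{main} and Corollary \ref{cor}.

\section{Preliminaries}

Put $\Lambda=\Z[t^{\pm1}]$ and $\Lambda_\Q=\Q[t^{\pm1}]$. For a knot $K$, let $\pi(K)$ be its group, $\mu$ a meridian, $M_K$ its zero surgery, and $-K$ its reversed mirror image. The Alexander module is $A(K)=\pi(K)'/\pi(K)''=H_1(M_K;\Lambda)$. On it $t-1$ acts invertibly, and it carries the non-singular Blanchfield form $\Bl$. A closed curve $c$ having linking number zero with $K$ determines a class $[c]_K\in A(K)$, up to multiplication by $\pm t^k$.

\begin{define}
Let $\gamma\in\pi(K)$. Represent $\gamma$ by an embedded arc with both ends on $K$. Thicken the arc to a narrow disc which meets $K$ once at each end, with opposite signs. The boundary of this disc is a \emph{lasso} for $\gamma$.
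\end{define}

A lasso for $\gamma$ is freely homotopic to $[\mu,\gamma]$, and it is also a lasso for $\gamma\mu^k$. If $\gamma\in\pi(K)'$, then the lasso and $\gamma$ generate the same submodule of $A(K)$.

\begin{define}
Let $c=c_1\cup\dots\cup c_k$ be an unlink in the complement of a link $R$, and let $J_1,\dots,J_k$ be knots. Replace a neighbourhood of $c_i$ by the exterior of $J_i$, matching meridians with longitudes. The ambient manifold is again $S^3$, and the image of $R$ is an \emph{infection} of $R$ along $c$.
\end{define}

If the $c_i$ bound disjoint discs, then infection only alters $R$ inside ball neighbourhoods of these discs. If $R$ is a knot and each $c_i$ has linking number zero with it, then the Alexander modules of $R$ and of the infected knot are isometric, by an isometry which respects the classes of curves in the complement of $R\cup c$.

We shall need the following facts about the von Neumann invariant $\rho(M,\varphi)$ of a closed oriented 3-manifold $M$ and a homomorphism $\varphi\colon\pi_1(M)\to\Gamma$.
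\begin{enumerate}
\item[(R1)] There is a constant $C$, depending only on $M$, with $|\rho(M,\varphi)|\le C$ for all $\varphi$ \cite{cheegergromov}.
\item[(R2)] Let $\Gamma=N\rtimes\Z$, where $N$ is a finite abelian $p$-group. If $\varphi$ extends over a compact oriented topological 4-manifold $W$ with boundary $M$, then $|\rho(M,\varphi)|\le 2\dim H_2(W;\Z/p)$. Indeed $\rho$ is the difference of the $L^2$ and ordinary signatures of $W$. The group $\Gamma$ is amenable and lies in Strebel's class $D(\Z/p)$, so the second $L^2$-Betti number of $W$ is at most $\dim H_2(W;\Z/p)$ \cite{chaorr}, \cite[Theorem 3.11]{cha14}.
\item[(R3)] Let $K$ be an infection of a knot $R$ by $J_1,\dots,J_k$. If $\varphi$ maps the group of each $J_i$ onto a cyclic group of finite order $d_i$, then $\varphi$ induces a homomorphism $\varphi_R$ on $\pi_1(M_R)$, and
\[
\rho(M_K,\varphi)=\rho(M_R,\varphi_R)+\sum_i\frac1{d_i}\sum_{\omega^{d_i}=1}\sigma_\omega(J_i),
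\]
where $\sigma_\omega$ is the Levine--Tristram signature \cite[Lemma 2.3]{chl}, \cite{chaorr}.
\end{enumerate}

The next theorem is the case of \cite[Theorem 1.5]{cft} in which the infecting string link is a split union of knotted strands.

\begin{theorem}[Cochran--Friedl--Teichner]\label{cft}
Let a link $L$ bound slice discs $\Delta\subseteq B^4$, and let $c$ be an unlink in $S^3\setminus L$ whose components are null-homotopic in $B^4\setminus\Delta$. Then every infection of $L$ along $c$ is topologically slice.
\end{theorem}

Finally we recall twist spinning. Let $(B^3,k)$ be the knotted arc associated to a knot $K$. Then $(B^3,k)\times[0,1]$ is a slice disc for $K\#{-K}$. Rotating $k$ through $n$ full turns about the axis joining its ends, as the last coordinate runs from $0$ to $1$, gives another smooth disc with the same boundary. We call it the \emph{$n$-twisted disc}. Its group is $\pi(K)$. For $x\in\pi(K)$, let $x^+$ and $x^-$ be the corresponding elements in the two halves of $\pi(K\#{-K})$. With the appropriate direction of rotation, inclusion into the disc complement sends $x^+$ to $x$ and $x^-$ to $\mu^nx\mu^{-n}$.

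\section{Bounding the genus of infected knots}

We begin with the upper bound.

\begin{theorem}\label{upper}
Let $R$ bound a smooth surface $F\subseteq B^4$, and let $c$ be an unlink in $S^3\setminus R$ whose components are null-homotopic in $B^4\setminus F$. Then every infection of $R$ along $c$ bounds a locally flat copy of $F$ in $B^4$.
\end{theorem}

\noindent\textbf{Proof.} As in \cite{cft}, we work in a neighbourhood of the null-homotopies. Choose generically immersed discs $\delta_i\subseteq B^4\setminus F$ with $\partial\delta_i=c_i$. Distinct discs have algebraic intersection number zero, because $c$ is an unlink. Add cusps so that each disc has self-intersections, and so that their signs sum to zero. Let $N$ be a regular neighbourhood of the discs together with a tree in $S^3\setminus R$ which meets each $c_i$ once.

The manifold $N$, with the zero-framed link $c$ in its boundary, depends only on the numbers and signs of the double points. The same pattern arises from finger moves on standard discs for an unlink. In that model, attaching a 2-handle along each Whitney circle turns $N$ into a 4-ball, in which $c$ bounds standard discs, together with one 1-handle for each finger. Cancel these 1-handles by further 2-handles. All of the attaching circles may be taken in the frontier of $N$ in $B^4$. We have now exhibited $N$ as the exterior of slice discs, the cocores, for a link $L$ in a 3-sphere in which $c$ is a zero-framed unlink.

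Each $c_i$ is null-homotopic in $N$. By Theorem \ref{cft}, the infection of $L$ by the given knots is topologically slice. Let $N'$ be the exterior of its slice discs. Then $\partial N'$ is obtained from $\partial N$ by the given infection. So we may remove $N$ from $B^4$ and glue in $N'$ along the frontier. The result is a 4-manifold $X$ with boundary $S^3$. It contains $F$, and $\partial F$ is now the infected knot.

The group of $B^4\setminus N$ is normally generated by meridians of the $c_i$. These lie in $\partial X$, so this group has trivial image in $\pi_1(X)$. The group of $N'$ is normally generated by meridians of $L$. These are the attaching circles above, so they too are trivial in $\pi_1(X)$. Hence $X$ is simply connected. Since $\chi(N')=\chi(N)$, we have $\chi(X)=1$. Therefore $X$ is contractible, and it is homeomorphic to $B^4$ by Freedman's theorem \cite{fq}. \hfill$\square$\\

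In the lower bound it matters that the infecting knots do not depend on the curves.

\begin{theorem}\label{lower}
Given a knot $R$ and positive integers $g$ and $k$, there are knots $J_1,\dots,J_k$ with the following property. Let $c$ be an unlink whose components have linking number zero with $R$, partitioned into $k$ numbered sets, each a single curve or a pair of curves. Let $K$ be the infection of $R$ which uses $J_l$ on the $l$th set if it is a single curve, and $J_l$ and its mirror image if it is a pair. Suppose that $\gt(K)=h\le g$. Then there is a homomorphism $f$ from $A(R)$ to a $\Lambda$-module such that:
\begin{enumerate}
\item $f$ kills the class of each single curve.
\item The images of the two curves of each pair generate the same submodule.
\item The kernel $P$ of $f\otimes\Q$ has a submodule $P_0$ such that $\Bl(P_0,P)=0$ and $P/P_0$ is generated by $2h$ elements.
\end{enumerate}
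\end{theorem}

\noindent\textbf{Proof.} Let $C$ be the constant of (R1) for $M_R$. Choose integers
\[
N_l>C+4g+2(N_1+\dots+N_{l-1}),
\]
and let $J_l$ be the sum of $N_l$ trefoils of positive signature. For a prime power $d$, let $\rho_d$ be the average signature of this trefoil over the $d$th roots of unity, and put $\rho_1=0$. The signature is $2$ at $e^{2\pi i\theta}$ for $\frac16<\theta<\frac56$, and it is $0$ outside the closure of this interval. Hence $1\le\rho_d\le2$ for $d>1$.

Let $F$ be a locally flat surface of genus $h$ bounded by $K$. It has a normal bundle \cite[Section 9.3]{fq}, which we trivialise so that curves on $F$ push off to null-homologous curves. Let $H$ be a handlebody whose boundary is $F$ capped off by a disc, and attach $H\times S^1$ to the exterior of $F$ along $F\times S^1$. This gives a 4-manifold $W$ with $\partial W=M_K$ and $\chi(W)=2h$, for which $H_1(M_K)\to H_1(W)$ is an isomorphism. By duality $H_3(W)=0$ and $H_2(W)\cong\Z^{2h}$. Put $A_W=H_1(W;\Lambda)$, and let $f$ be the composition $A(R)\cong A(K)\to A_W$.

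Let $N$ be a quotient module of $A_W$ of prime power order. It determines a homomorphism $\pi_1(W)\to N\rtimes\Z$. The meridian of each infecting knot maps into the abelian normal subgroup $N$. So the group of that knot has cyclic image, of order equal to that of the corresponding curve in $N$. By (R1), (R2) and (R3),
\begin{equation}\label{ineq}
\Big|\sum_l N_l s_l\Big|\le C+4g,
\end{equation}
where $s_l=\rho_d$ for a single curve of order $d$, and $s_l=\rho_d-\rho_{d'}$ for a pair with orders $d$ and $d'$. In all cases $|s_l|\le2$.

Suppose that (1) or (2) fails, and let $l$ be the largest index at which this happens. Then $s_{l'}=0$ for all $l'>l$ and all $N$. Finitely generated $\Lambda$-modules are residually finite \cite{hall}, and a finite module is the sum of its primary parts. So we may choose $N$ in which the single curve survives, or in which exactly one curve of the pair survives. Then $|s_l|\ge1$, which contradicts \eqref{ineq}.

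For (3), take coefficients in the principal ideal domain $\Lambda_\Q$. Then $P$ is the image of $\partial\colon H_2(W,M_K)\to H_1(M_K)$. The module $H_1(W)$ is torsion, since $t-1$ acts invertibly on it. By duality $H_i(W)$ is torsion for all $i\neq2$, and so $H_2(W,M_K)$ has rank $\chi(W)=2h$. Let $P_0$ be the image of its torsion submodule. Then $P/P_0$ is a quotient of $\Lambda_\Q^{2h}$. If $x\in H_2(W,M_K)$ is torsion, then $\Bl(\partial x,y)$ is, up to sign, the linking pairing in $W$ of $x$ with the image of $y$ in $H_1(W)$; see \cite[Chapter 2]{hillman}. This vanishes when $y\in P$. \hfill$\square$\\

We now describe the handles mentioned in the introduction. Let $D$ be a knot with Seifert surface $\Sigma$. Let $T_1,\dots,T_g$ be disjoint once-punctured tori, each meeting $\Sigma$ in one arc of their common boundary, and write $T$ for their union. Then $\Sigma\cup T$ is a Seifert surface for a knot $R$. Regard $T_j$ as a disc with two bands, with core curves $\alpha_j$ and $\beta_j$. Let $m_j$ be a small circle around the band of $\beta_j$.

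\begin{lemma}\label{handles}
Suppose that each $\beta_j$ is null-homologous in $S^3\setminus\Sigma$, and that the Seifert form of $T$ is a direct sum of blocks $\left(\begin{smallmatrix}0&1\\0&0\end{smallmatrix}\right)$ in the basis $\alpha_j,\beta_j$. Then there is an isometry $\psi\colon A(D)\to A(R)$ such that:
\begin{enumerate}
\item $\psi[\alpha_j]_D$ and $[m_j]_R$ generate the same submodule.
\item If $c\subseteq S^3\setminus(D\cup T)$ has linking number zero with $D$, then $\psi[c]_D$ equals $[c]_R$ modulo the submodule generated by the $[m_j]_R$.
\end{enumerate}
\end{lemma}

\noindent\textbf{Proof.} Let $V$ be a Seifert matrix for $\Sigma$, and let $\ell$ be the matrix of linking numbers of the chosen basis with the $\alpha_j$. The module $A(R)$ has presentation matrix
\[
\begin{pmatrix} tV-V^T & (t-1)\ell & 0\\ (t-1)\ell^T & 0 & tI\\ 0 & -I & 0\end{pmatrix}.
\]
The generators are the dual basis of $H_1(S^3\setminus(\Sigma\cup T))$. This consists of classes $e_i$ dual to the basis of $H_1(\Sigma)$, circles $m_j'$ around the bands of the $\alpha_j$, and the circles $m_j$.

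The third block of relations says that $m_j'=0$. The first then gives the relations of $A(D)$. The second says that $m_j$ is a unit multiple of $(t-1)\sum_i\ell_{ij}e_i$, and $\sum_i\ell_{ij}e_i$ is the class of $\alpha_j$ in $A(D)$. So $\psi(e_i)=e_i$ defines an isomorphism satisfying (1). On these generators the Blanchfield form is $1-t$ times the inverse of the presentation matrix, up to conventions \cite{fp}. The upper left block of that inverse is $(tV-V^T)^{-1}$, so $\psi$ is an isometry.

Cutting the exterior of $D\cup T$ along $\Sigma$ gives the exterior of $\Sigma\cup T$. Hence the first homology of its infinite cyclic cover is generated over $\Lambda$ by the $e_i$, $m_j'$ and $m_j$. Statement (2) holds for each of these generators. \hfill$\square$\\

The last result of this section is needed only for Corollary \ref{cor}.

\begin{proposition}\label{re}
The set of pairs consisting of a diagram of a knot $K$ and an integer $g\ge\gt(K)$ is recursively enumerable.
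\end{proposition}

\noindent\textbf{Proof.} A \emph{transverse pair} is two copies of $S^2\times D^2$ plumbed once. An immersion of a union of transverse pairs is \emph{$\pi_1$-null} if every loop in its image is null-homotopic in the ambient manifold. It has \emph{algebraically trivial intersections} if the double points of the core spheres, other than the plumbing points, can be paired by Whitney discs. By \cite[Theorem 6.1]{fq}, an immersion with both properties is s-cobordant rel boundary to a topological embedding; see also \cite{ckp}.

Let $F$ be an abstract surface of genus $g$ with one boundary component. A \emph{certificate} consists of:
\begin{enumerate}
\item A compact oriented PL 4-manifold $V$, whose boundary is the union of $F\times S^1$ and the exterior of $K$, with the circle fibres as meridians, such that $V\cup(F\times D^2)$ is simply connected with second Betti number $2k$.
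\item A $\pi_1$-null PL immersion in $V$ of $k$ transverse pairs with algebraically trivial intersections.
\end{enumerate}
Each of these conditions is witnessed by finitely many simplicial maps, so certificates can be enumerated.

Given a certificate, $V$ is s-cobordant rel boundary to a manifold of the form $V'\mathbin{\#}k(S^2\times S^2)$. Then $V'\cup(F\times D^2)$ is contractible with boundary $S^3$. So it is a 4-ball, and $\gt(K)\le g$.

Conversely, let $V'$ be the exterior of a locally flat surface of genus $g$ for $K$. Its Kirby--Siebenmann invariant vanishes by additivity. Hence $V=V'\mathbin{\#}k(S^2\times S^2)$ is smoothable for some $k$ \cite[Section 8.6]{fq}. The added summands contain a simply connected open subset of $V$ with hyperbolic intersection form. A hyperbolic basis is represented there by framed immersed spheres, and these provide (2). \hfill$\square$

\section{The Reduction}

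Fix a non-empty recursively enumerable set $S\subseteq\Z$. The knots $K_e$ are built in five steps.

\vskip 4pt
\noindent\textbf{Step 1: The equations.} By the theorem of Davis, Putnam, Robinson and Matiyasevich \cite{matiyasevich}, $S$ is the set of first coordinates of the integer zeros of an integer polynomial. For each of its variables $x$, add a new variable $x'$ and the equation $x^2=x'$. If $x$ and $x^2$ both lie in $\frac12\Z$, then $x\in\Z$. So we obtain a finite set $\mathcal E$ of integer polynomials in $x_1,\dots,x_s$ with two properties:
\begin{enumerate}
\item If $e\in S$, then $\mathcal E$ has a common zero in $\Z^s$ with $x_1=e$.
\item If $\mathcal E$ has a common zero in $(\frac12\Z)^s$ with $x_1=e$, then $e\in S$.
\end{enumerate}

A word $w=i_1\dots i_k$ in the letters $1,\dots,s$ stands for the monomial $x^w=x_{i_1}\cdots x_{i_k}$. Let $w'$ denote $w$ with its last letter removed. Choose a finite set $\mathcal W$ of non-empty words which contains the single letters, is closed under taking non-empty prefixes, and allows each $p\in\mathcal E$ to be written as $\sum p_wx^w$ with $w\in\mathcal W\cup\{\emptyset\}$ and $p_w\in\Z$. Put $m=|\mathcal W|$.

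\vskip 4pt
\noindent\textbf{Step 2: The blocks.} Let $\Phi=t^2-t+1$ and $\ep=t^6-1$. The knot $8_{20}$ is fibred, has unknotting number one, and has Alexander polynomial $\Phi^2$. So its Alexander module is $\Lambda/(\Phi^2)$, in which
\[
\ep^2=0,\qquad t^{6n}=1+n\ep .
\]
A \emph{block} is a copy of $8_{20}$. For $i=1,\dots,s$, let $Q_i$ be the connected sum of the following blocks:
\begin{enumerate}
\item One \emph{working block}, named $w$, for each $w\in\mathcal W$ with last letter $i$.
\item Two \emph{reference blocks} for each of these working blocks.
\item If $i=1$, one further block, named $o$.
\end{enumerate}

Let $\Pi=\pi(Q_1\#\cdots\#Q_s)$ and $\Gamma=\Pi/[\Pi'',\Pi]$. Take Wirtinger presentations of the $\pi(Q_i)$ with one generator $\mu$ in common. Together they present $\Pi$. The group $\Pi/\Pi''$ is polycyclic, so $\Pi''$ is the normal closure of a finite set. Adding relations which say that the members of this set commute with the generators, we get a finite presentation of $\Gamma$ in which every relation has the form
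\begin{equation}\label{wirt}
y=vxv^{-1},
\end{equation}
where $x$ and $y$ are generators and $v$ is a word. Let $q$ be the number of relations. Let $Q_0$ be the sum of $q$ \emph{spare blocks}, also with a Wirtinger presentation containing $\mu$. Put
\[
g=m+q,\qquad D=(Q_0\#{-Q_0})\#(Q_1\#{-Q_1})\#\cdots\#(Q_s\#{-Q_s}).
\]
Let $I$ be a short arc of $D$, outside all the summands, near the base point.

Each block $j$ has a generator $a_j$ of its Alexander module, and gives two classes $a_j^\pm\in A(D)$. These classes generate mutually orthogonal summands, and $\Bl(a_j^\pm,a_j^\pm)=\pm\kappa/\Phi^2$ with $\kappa$ prime to $\Phi$. Define
\[
z_j=\ep a_j^+,\qquad d_j=a_j^--a_j^+,\qquad d_\emptyset=z_o .
\]
We single out three families of classes.
\begin{enumerate}
\item The $g$ \emph{handle classes} are $z_w-d_{w'}$ for $w\in\mathcal W$, and $z_j$ for each spare block $j$.
\item The \emph{test classes} are $\ep d_j$ for each block $j$ which is not spare, $\sum p_wd_w$ for each $p\in\mathcal E$, and the \emph{final test class}
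\[
a_r^--t^{6e}a_r^+=d_r-ez_r,
\]
where $r$ is a fixed reference block of $Q_1$.
\item The \emph{paired classes} are the pairs $(\eta^+,\eta^-)$, where $\eta$ is either $a_j$ for any block $j$, or $a_j+a_l$ for two distinct blocks of the same $Q_i$ with $i\ge1$.
\end{enumerate}

\vskip 4pt
\noindent\textbf{Step 3: The pairs.} For each $\eta$ as in (3), choose a lasso for a representative of $\eta$ inside the relevant summand $Q_i$, and take its mirror image inside $-Q_i$. Choose the spanning discs to be disjoint. These are the \emph{paired lassos}.

Let $\widetilde\pi$ be the group of the complement of $D$ and of ball neighbourhoods of these discs. It maps onto $\pi(D)$. Write each Wirtinger generator of $\pi(Q_i)$ as $x=c_x\mu c_x^{-1}$, with $c_\mu=1$, and represent $c_x$ by a loop which misses the balls. From now on $c_x^\pm$ and $x^\pm$ denote the resulting elements of $\widetilde\pi$, the two being mirror images. Every element of $A(D)$ is represented by a word of exponent sum zero in the $x^\pm$. Choose such a word for each handle class and each test class, using generators of $\pi(Q_0)$ other than $\mu$ only for the spare handle classes. For the final test class take the word
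\[
\gamma_e=\gamma^-\mu^{6e}(\gamma^+)^{-1}\mu^{-6e},
\]
where $\gamma^\pm$ represents $a_r^\pm$.

\vskip 4pt
\noindent\textbf{Step 4: The handles.} Let $\alpha_1,\dots,\alpha_g\in\widetilde\pi$ be the words for the handle classes. For each relation \eqref{wirt}, form the element
\[
\beta=(c_y^+)^{-1}v^+c_x^+\mu^k\in\widetilde\pi,
\]
with $k$ chosen to make the exponent sum zero. In any quotient of $\widetilde\pi$, the equation $[\mu,\beta]=1$ is equivalent to $y^+=v^+x^+(v^+)^{-1}$. This equation holds in $\Pi/\Pi''$, and $t-1$ acts invertibly on $\Pi'/\Pi''$. So $\beta$ maps into $\pi(D)''$. List these $q$ elements, followed by $m$ copies of the identity, as $\beta_1,\dots,\beta_g$.

Let $\Sigma$ be the fibre surface of $D$, so that $\pi_1(S^3\setminus\Sigma)=\pi(D)'$. Attach once-punctured tori $T_j$ to $\Sigma$ along subarcs of $I$, with bands following the images of $\alpha_j$ and $\beta_j$ in $\pi(D)'$. Each $\beta_j$ is null-homologous in $S^3\setminus\Sigma$. By twisting the bands and changing crossings between them, we arrange the Seifert form required by Lemma \ref{handles}.

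The kernel of $\widetilde\pi\to\pi(D)$ is normally generated by meridians of the arcs of the paired lassos. Push fingers of the bands across these arcs, by an isotopy fixing $D$ and carrying $\Sigma$ along, until the bands miss the balls and represent $\alpha_j$ and $\beta_j$ in $\widetilde\pi$ itself. Let $R$ be the boundary of $\Sigma\cup T$. It does not depend on $e$.

\vskip 4pt
\noindent\textbf{Step 5: The tests.} For the word of each test class choose a lasso whose arc has its ends on $I$ and represents that word in $\widetilde\pi$. Make the discs of these \emph{test lassos} disjoint from each other, from $T$, from the balls of Step 3, and from small discs spanning the $m_j$.

For the final test, start with an arc for $\gamma_0$. Arrange that, between $\gamma^-$ and $(\gamma^+)^{-1}$, it runs beside $I$ and passes once through a small meridian disc $E$ of $D$, which meets nothing else in the construction. Making $6e$ full twists along $E$, in the appropriate sense, leaves $R$ unchanged and produces a lasso for $\gamma_e$.

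Apply Theorem \ref{lower} to $R$ and $g$. The pairs are the paired lassos, and the single curves are the $m_j$ and the test lassos. Let $K_e$ be the resulting infection of $R$. The infecting knots do not depend on $e$. The final infection can be performed by pushing a finger of the knot along the whole of the arc and tying it up at the far end. Then $E$ meets $K=K_0$ in three points, and $K_e$ is obtained from $K$ by $6e$ full twists along $E$.

\vskip 4pt
The algebraic content of the construction is the following theorem, whose proof we leave until the end.

\begin{theorem}\label{algebra}
Let $P$ be a submodule of $A(D)\otimes\Q$ such that:
\begin{enumerate}
\item $P$ contains the handle classes and the test classes.
\item For all paired classes there are $u,u'\in\Lambda$ with $\eta^--u\eta^+\in P$ and $\eta^+-u'\eta^-\in P$.
\item There is a submodule $P_0\subseteq P$ such that $\Bl(P_0,P)=0$ and $P/P_0$ is generated by $2h$ elements, where $h\le g$.
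\end{enumerate}
Then $h=g$ and $e\in S$.
\end{theorem}

\noindent\textbf{Proof of Theorem \ref{main}.} Suppose that $\gt(K_e)=h\le g$. Let $f$ and $\psi$ be given by Theorem \ref{lower} and Lemma \ref{handles}. Since $f$ kills the $[m_j]_R$, the map $f\psi$ kills the handle classes, and it sends $[c]_D$ to $f[c]_R$ for every lasso $c$. So the kernel of $f\psi\otimes\Q$ satisfies the hypotheses of Theorem \ref{algebra}. Thus $\gt(K_e)\ge g$ for every $e$, and $\gt(K_e)\ge g+1$ if $e\notin S$.

We turn to the upper bounds. Let $(n_1,\dots,n_s)$ be an integer zero of $\mathcal E$, and put $n_0=0$. Let $Q_i^\circ$, $D^\circ$ and $R^\circ$ be the results of infecting along the paired lassos only. Then $D^\circ$ is the sum of the knots $Q_i^\circ\#{-Q_i^\circ}$, so it bounds the boundary sum $\Delta$ of their $6n_i$-twisted discs. In a collar $S^3\times[0,1]$ of $\partial B^4$, take the surface
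\[
(R^\circ\times[0,\tfrac12])\cup(T\times\{\tfrac12\})\cup(D^\circ\times[\tfrac12,1]),
\]
smooth its corners, and cap it off with $\Delta$. This is a smooth surface $F$ of genus $g$ bounded by $R^\circ$. Let $G=\pi_1(B^4\setminus F)$.

Any curve which misses $D^\circ\cup T$ can be pushed across the collar. In particular each $m_j$ is null-homotopic in $B^4\setminus F$. The loops $\alpha_j$ and $\beta_j$ are push-offs of loops on $F$, so they commute with $\mu$ in $G$. By the choice of the $\beta_j$, the assignment $x\mapsto x^+$ therefore defines a homomorphism $\Gamma\to G$. Moreover $x^-=\mu^{6n_i}x^+\mu^{-6n_i}$ in $G$, for each generator $x$ of $\pi(Q_i)$.

This substitution turns the word of each test class, and of each handle class which is not spare, into an element of $\Gamma'$ with the same image in $G$. Its class in $\Gamma'/\Gamma''=\Pi'/\Pi''$ is found by the substitution $a_j^+\mapsto a_j$, $a_j^-\mapsto t^{6n_i}a_j$. For a block $j$ of $Q_i$, this sends $d_j$ to $n_iz_j$.

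Let $\overline\Gamma$ be the quotient of $\Gamma$ by the $m$ relations $[\mu,\alpha_j]=1$ which come from the classes $z_w-d_{w'}$. The map $\Gamma\to G$ factors through $\overline\Gamma$. The module $\overline\Gamma{}'/\overline\Gamma{}''$ is the quotient of $\Pi'/\Pi''$ by these classes. In it, induction on the length of $w$ gives $d_w=n^wz_o$. Hence
\[
\ep d_j=0,\qquad \sum p_wd_w=p(n)z_o=0,\qquad d_r-ez_r=(n_1-e)z_r .
\]
If a word $\gamma$ has zero class in this module, then it lies in $\overline\Gamma{}''$, which is central. So $[\mu,\gamma]=1$ in $G$. Thus every test lasso other than the final one is null-homotopic in $B^4\setminus F$, and so is the final one if $n_1=e$.

If $e\in S$, we may choose $n_1=e$, and Theorem \ref{upper} gives $\gt(K_e)\le g$. For arbitrary $e$, choose any integer zero of $\mathcal E$, which exists because $S$ is non-empty. Add a tube to $F$ along an arc representing $\gamma_e$. This imposes the relation $[\mu,\gamma_e]=1$ on $G$, and Theorem \ref{upper} gives $\gt(K_e)\le g+1$. This proves Theorem \ref{main}, subject to Theorem \ref{algebra}. \hfill$\square$\\

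\noindent\textbf{Proof of Corollary \ref{cor}.} The problem reduces to the halting problem by Proposition \ref{re}. For the converse, apply Theorem \ref{main} to the halting set. Robert Myers \cite{myers} proved that every link in a compact oriented 3-manifold with no spherical boundary components is smoothly concordant, in that manifold, to a link with hyperbolic exterior. Let $K'$ be such a knot concordant to $K$ in the exterior of $\partial E$, and let $K_e'$ be the result of $6e$ full twists on $K'$ along $E$.

Twisting is a Dehn filling along $\partial E$, so $K_e'$ is concordant to $K_e$ and has the same topological 4-genus. By Thurston's Dehn surgery theorem, $K_e'$ is hyperbolic for all but finitely many $e$. If $E$ is placed in a level plane, then twisting creates no new maxima. So the bridge numbers of the $K_e'$ are bounded by some $b$. A diagram of $K_e'$ is computable from $e$, and the finitely many exceptions can be treated separately. \hfill$\square$\\

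It remains to prove Theorem \ref{algebra}.\\

\noindent\textbf{Proof of Theorem \ref{algebra}.} Let $M=(A(D)\otimes\Q)/P$, and use the same names for classes and for their images in $M$. Let $\zeta=e^{\pi i/3}$. Write $\ep=\Phi\theta$, where $\theta=(t^2-1)(t^2+t+1)$, and note that $|\theta(\zeta)|^2=12$. The elements of $M$ killed by $\ep$ form a vector space over $\Q(\zeta)=\Lambda_\Q/(\Phi)$. By the first family of test classes, it contains $d_j$ for each block $j$ which is not spare. It also contains every $z_j$. Let $U$ be the span of the $z_j$.

We first make two observations about paired classes. If $\eta^+\ne0$ in $M$, then $uu'\equiv1$ modulo $\Phi$, so $u(\zeta)$ is a unit of $\Z[\zeta]$. If $\eta^+=0$, we may take $u=1$. So we may always assume that
\begin{equation}\label{unit}
|u(\zeta)|=1 .
\end{equation}
Next suppose that $\eta$ involves no spare block and that $\ep\eta^+\neq0$. Since $\ep\eta^-=\ep\eta^+$, we have $u(\zeta)=1$. Hence $u=1+\xi\ep$ modulo $\Phi^2$, where $\theta(\zeta)\xi\in\Z[\zeta]$, and
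\begin{equation}\label{slope}
\eta^--\eta^+=\xi\,\ep\eta^+ .
\end{equation}
When $\eta=a_j$ we write $u_j$ and $\xi_j$ for $u$ and $\xi$.

\vskip 4pt
\noindent\textbf{Claim 1.} \emph{We have $\dim U\le2m+1$. If equality holds, then $z_o$ and the $2m$ classes $z_j$ of the reference blocks are linearly independent.}
\vskip 4pt

Let $w$ be a working block with reference blocks $j$ and $l$. Let $V_w$ be the span of $z_j$ and $z_l$, unless both vanish, in which case let it be the span of $d_w$. Then $d_w\in\Q(\zeta)z_w+V_w$. Indeed, if $z_w\ne0$ this follows from \eqref{slope} for $a_w$. If $z_w=0$ and, say, $z_j\ne0$, it follows from \eqref{slope} for $a_j$ and for $a_w+a_j$. In the remaining case it holds by definition.

Now $z_w=d_{w'}$, and $z_j=0$ for each spare block. By induction on length, $U$ lies in $\Q(\zeta)z_o+\sum_wV_w$. This space has dimension at most $2m+1$. Equality requires every $V_w$ to have dimension two and the sum to be direct, with $z_o\neq0$. This proves Claim 1.

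\vskip 4pt
\noindent\textbf{Claim 2.} \emph{We have $h=g$ and $\dim U=2m+1$.}
\vskip 4pt

Let $Z$ be the space of linear relations $(c_j)$ among the $z_j$ in $M$. There are $3m+q+1$ blocks, so $\dim Z\ge g$ by Claim 1. Consider the following elements of $P$: the class $y_j=a_j^--u_ja_j^+$ for each block $j$, and the class $\sum c_j\ep a_j^+$ for each member of a basis of $Z$.

The $y_j$ are mutually orthogonal, and $\Bl(y_j,y_j)=(u_j\bar u_j-1)\kappa/\Phi^2$. By \eqref{unit}, every Blanchfield pairing between the chosen elements lies in $\Phi^{-1}\Lambda_\Q/\Lambda_\Q\cong\Q(\zeta)$. Their Gram matrix has the form
\[
\mathcal G=\begin{pmatrix}H&C'\\C&0\end{pmatrix},
\]
where $H$ is diagonal. Up to non-zero scalings of its columns, $C$ has the chosen basis of $Z$ as its rows. Likewise $C'$ is a rescaled conjugate transpose of $C$. So $\mathcal G$ has rank at least $2\dim Z$.

On the other hand, pairing with the chosen elements is a linear map on $P$ which kills $P_0$. Its image is therefore generated by $2h$ elements. As $\Lambda_\Q$ is a principal ideal domain, so is the submodule spanned by the rows of $\mathcal G$. Thus
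\[
2g\le2\dim Z\le\operatorname{rank}\mathcal G\le2h\le2g,
\]
and Claim 2 follows.

\vskip 4pt
We can now read off a solution of the equations. By the two claims, $z_o$ and the reference classes are independent. If $j$ and $l$ are distinct reference blocks of the same $Q_i$, then \eqref{slope} gives
\[
\xi_jz_j+\xi_lz_l=d_j+d_l\in\Q(\zeta)(z_j+z_l).
\]
So $\xi_j=\xi_l$. Call this common value $x_i$.

We show by induction on length that $d_w=x^wz_o$. Let $w$ have last letter $i$ and reference blocks $j$ and $l$. Then $z_w=d_{w'}=x^{w'}z_o$. Applying \eqref{slope} to $a_w+a_j$ and to $a_w+a_l$ gives scalars $\xi$ and $\xi'$ with
\[
d_w=\xi z_w+(\xi-x_i)z_j=\xi'z_w+(\xi'-x_i)z_l .
\]
Independence forces $\xi=x_i$, so $d_w=x_iz_w=x^wz_o$. The test classes now give $p(x)=0$ for all $p\in\mathcal E$, and $x_1=e$.

Finally we show that $x_i\in\frac12\Z$. Let $j$ be a reference block of $Q_i$. The class $z_l$ of every block $l$ which is not a reference block is a multiple of $z_o$. Hence $c_j=0$ for every relation in $Z$. The row and column of $\mathcal G$ belonging to $y_j$ therefore vanish off the diagonal. Deleting them leaves a matrix which still has rank at least $2g$, and $\mathcal G$ has rank exactly $2g$. So the diagonal entry vanishes as well, that is, $u_j\bar u_j\equiv1$ modulo $\Phi^2$.

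Since $\bar\ep\equiv-\ep$, we have $u_j\bar u_j\equiv1+(x_i-\bar x_i)\ep$. Thus $x_i$ is a real element of $\Q(\zeta)$, and so it is rational. As $\theta(\zeta)x_i\in\Z[\zeta]$, its norm $12x_i^2$ is an integer, whence $x_i\in\frac12\Z$. By Step 1, $e\in S$. \hfill$\square$

\end{document}
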